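\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\newcommand{\lm}{\longrightarrow}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\s}{\sigma}
\DeclareMathOperator{\send}{\mathcal{E}\!\mathit{nd}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\vol}{vol}

\title{Hilbert's Four Square Theorem with Linear Degree Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Hilbert showed in 1893 that a non-negative ternary form of degree $d$ is a sum of four squares of rational functions, with denominators of degree $O(d^2)$. We prove that denominators of degree $O(d)$ suffice, which is the optimal order of growth. The result holds on every smooth real projective surface, and is obtained by deforming a quaternion algebra on a double cover.
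\end{abstract}
\maketitle

In this paper, surfaces are smooth, projective and geometrically connected over $\R$ or $\C$. Vector bundles on a real surface live on its complex points unless they are called real. If $x=(x_1,\ldots,x_r)$ is a tuple of real sections of a line bundle, we write $|x|^2=\sum x_i^2$.

\section{Introduction} \label{sintro}

Let $f$ be a real ternary form of degree $d$ which takes no negative values. Hilbert \cite{H} proved that $f$ is a sum of squares of rational functions, and his proof yields four squares (see also \cite{La}). Three do not suffice in general \cite{CEP}, while Pfister \cite{P} showed that four suffice on any real surface. The degrees involved are less well understood than the number of squares. Hilbert's induction lowers the degree by 4 at each step, so his denominators have degree of order $d^2$. Blekherman, Sinn, Smith and Velasco \cite{BSSV} improved his estimate for sum of squares multipliers and treated ruled surfaces, but their bounds are still quadratic. The general bound of Lombardi, Perrucci and Roy \cite{LPR} is a tower of five exponentials. In the other direction, Blekherman, Smith and Velasco \cite{BSV} found forms which need a multiplier of degree about $d$.

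We show that the true order of growth is linear, even if only four squares are allowed. More precisely, there is always an identity
$$ q^2 f = p_1^2+p_2^2+p_3^2+p_4^2, \qquad q\neq 0, \quad \deg q \leq 12527\,d .$$
The same constant works for non-negative sections of $L^{2}$ on any surface $X$ with real points, as long as $L$ is very ample and $H^1(X,L^2)=H^2(X,L)=0$ (theorem~\ref{tfour}). If $X$ has no real points, we find five real sections of $L^{232}$, not all zero, whose squares sum to zero. We have made no effort to lower the constants, and we do not treat varieties of higher dimension.

The proof takes place on the double cover $Y$ given by $w^2+f=0$, which has no real points when $f$ is positive. This cover was used by Colliot-Th\'el\`ene \cite{CT} and Benoist \cite{B1} to study sums of three squares, which are detected by a line bundle on $Y$. For general $f$ that line bundle does not exist, and we use in its place a quaternion algebra $A$ on the complex surface $Y_{\C}$. A condition on the class of $A$ in $H^2(Y(\C),\Z/2)$ forces a rank four bundle attached to $A$ to carry a quaternionic structure. Two general sections of a twist of this bundle then give a vanishing sum of squares. Since $A$ itself satisfies no reality condition, it can be built for one special $f$ and carried to a general one by complex deformation theory. This way of producing algebras is due to de Jong \cite{dJ}, whose period-index theorem was extended to real surfaces in \cite{B2}.

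The little that we need about quaternion algebras is collected in section~\ref{sreview}. Section~\ref{sbimod} explains how they give sums of squares. We construct the initial algebra in section~\ref{smodel} and deform it in section~\ref{sdeform}. The degree bounds are deduced in section~\ref{ssquares}.

\section{Review of Quaternion Algebras on Surfaces} \label{sreview}

Let $Y$ be a complex surface. A {\em quaternion algebra} on $Y$ is a locally trivial bundle $A$ of algebras with fibre $M_2(\C)$. It may be topological or holomorphic, and in the second case it is an Azumaya algebra of degree two. We write $A^0$ for its trace zero part and $\det$ for its reduced norm. The obstruction to lifting its structure group from $PGL_2$ to $SL_2$ is denoted by $w_2(A)\in H^2(Y,\Z/2)$.

\begin{defn}
Let $A,A'$ be quaternion algebras. A {\em normed $(A,A')$-bimodule} is a rank four bundle $M$ of $(A,A')$-bimodules, together with a non-degenerate quadratic form $Q$ with values in the trivial line bundle, such that
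$$Q(ava')=\det(a)Q(v)\det(a').$$
\end{defn}

We write $\langle\ ,\ \rangle$ for the symmetric bilinear form with $\langle v,v\rangle=Q(v)$. Locally, $M$ is the bimodule $M_2(\C)$ with $Q=\det$. Hence $\send M\simeq A\otimes A'^{op}$, and a tensor product $M\otimes_{A'}M'$ of normed bimodules is normed by $Q(v\otimes v')=Q(v)Q(v')$.

The automorphism group of the local model of $(A,M,A')$ is $(SL_2\times SL_2)/\pm 1$. It preserves the 4-form $\frac14\, v_{11}\wedge v_{12}\wedge v_{21}\wedge v_{22}$ in the matrix coordinates. We thus obtain a volume form $\vol$ on $M$, which satisfies
\begin{equation} \label{evol}
\vol(v_1,v_2,v_3,v_4)^2=\det(\langle v_k,v_l\rangle).
\end{equation}

\begin{lemma} \label{lnormed}
\begin{enumerate}
\item If $w_2(A)=w_2(A')$, then a normed $(A,A')$-bimodule exists.
\item If $A,A'$ are holomorphic, then every normed $(A,A')$-bimodule has a unique compatible holomorphic structure. Isomorphisms of such normed bimodules are holomorphic.
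\end{enumerate}
\end{lemma}
\textbf{Proof.}
A normed bimodule is a lift of the principal $PGL_2\times PGL_2$-bundle of $(A,A')$ to the double cover $(SL_2\times SL_2)/\pm1$. The obstruction to such a lift is $w_2(A)+w_2(A')$. A lift is a covering space of the original principal bundle, so inherits a unique complex structure from it.
\qed \vspace{2mm}

The next result is standard (see \cite{dJ}).

\begin{prop} \label{pdeform}
Let $\mathcal{Y}\lm T$ be a smooth projective family of surfaces over a complex variety. Let $A$ be a holomorphic quaternion algebra on the fibre over $t_0$, with $H^2(A^0)=0$. Then $A$ extends to an Azumaya algebra on $\mathcal{Y}\times_T S$ for some \'etale neighbourhood $(S,s_0)$ of $(T,t_0)$.
\end{prop}
\textbf{Proof.}
The obstructions to deforming the $PGL_2$-bundle of $A$ lie in $H^2(A^0)$. Hence $A$ extends compatibly to all infinitesimal neighbourhoods of the fibre. By Grothendieck's existence theorem it extends over $\widehat{\calo}_{T,t_0}$, and Artin approximation \cite{Ar} gives $S$.
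\qed

\section{Quaternionic bimodules} \label{sbimod}

Now let $Y$ be a real surface and $\s$ be complex conjugation on $Y(\C)$. A quaternion algebra $A$ on $Y(\C)$ has a conjugate $A^{\dagger}$. Its fibre at $y$ consists of symbols $b^{\dagger}$ with $b\in A_{\s y}$, where $b\mapsto b^{\dagger}$ is antilinear and reverses products. In the same way, a normed $(A',A)$-bimodule $M$ gives a normed $(A^{\dagger},A'^{\dagger})$-bimodule $M^{\dagger}$, with
$$(a'ma)^{\dagger}=a^{\dagger}m^{\dagger}a'^{\dagger}, \qquad Q(m^{\dagger})=\overline{Q(m)}.$$
Since $\s$ is antiholomorphic, conjugates of holomorphic objects are holomorphic.

\begin{defn} \label{dquat}
A {\em quaternionic bimodule} for $A$ is a normed $(A,A^{\dagger})$-bimodule $\Lambda$, together with a continuous family of antilinear maps $j:\Lambda_y\lm\Lambda_{\s y}$, such that
$$ j(avb^{\dagger})=b\,j(v)\,a^{\dagger}, \qquad Q(jv)=\overline{Q(v)}, \qquad j^2=-1$$
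for all $a\in A_y$, $b\in A_{\s y}$ and $v\in\Lambda_y$.
\end{defn}

Quaternionic bimodules pull back along continuous maps which commute with $\s$. Note also that $v^{\dagger}\mapsto jv$ is an isomorphism of normed bimodules $\Lambda^{\dagger}\lm\Lambda$. So if $A$ is holomorphic, lemma~\ref{lnormed} shows that $\Lambda$ is automatically holomorphic and that $j$ is antiholomorphic.

\begin{prop} \label{ptransport}
If $A$ has a quaternionic bimodule and $w_2(A')=w_2(A)$, then $A'$ has a quaternionic bimodule.
\end{prop}
\textbf{Proof.}
Choose a normed $(A',A)$-bimodule $M$ and put
$$\Lambda'=M\otimes_A\Lambda\otimes_{A^{\dagger}}M^{\dagger}, \qquad j(m\otimes v\otimes n^{\dagger})=n\otimes jv\otimes m^{\dagger}.$$
The first identity of definition~\ref{dquat} shows that this $j$ is well defined. All three identities for $\Lambda'$ can then be read off from the formula.
\qed \vspace{2mm}

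The basic examples come from vector bundles.

\begin{lemma} \label{lexample}
Let $G$ be a holomorphic bundle of rank two and $D=\det G$. Suppose that $\s$ lifts to an antiholomorphic, fibrewise antilinear map $\kappa$ of $D^{-1}$ with $\kappa^2=-1$. Then $\send G$ has a quaternionic bimodule.
\end{lemma}
\textbf{Proof.}
Let $\Lambda_y=G_y\otimes\overline{G_{\s y}}\otimes D_y^{-1}$ and define
$$a(x\otimes\bar z\otimes n)b^{\dagger}=ax\otimes\overline{bz}\otimes n, \qquad j(x\otimes\bar z\otimes n)=z\otimes\bar x\otimes\kappa n .$$
The first and third identities of definition~\ref{dquat} hold. The determinant is a quadratic form on $\Lambda_y$ with values in $D_y\otimes\overline{D_{\s y}}\otimes D_y^{-2}$. This line bundle is trivialised by $\kappa$, so we get a holomorphic norm $Q$.

Now $v\mapsto\overline{Q(jv)}$ is a second holomorphic norm, so equals $\lambda Q$ for a constant $\lambda$. From $j^2=-1$ we see that $\lambda\bar\lambda=1$. Multiplying $Q$ by a square root of $\lambda$ gives the remaining identity.
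\qed \vspace{2mm}

We call a bundle {\em generically generated} if its global sections span some fibre.

\begin{prop} \label{pgram}
Let $\Lambda$ be a quaternionic bimodule for a holomorphic algebra. Let $N$ be a real line bundle with $H^0(N)\neq0$ such that $\Lambda\otimes N$ is generically generated. Then there are real sections $y_0,\ldots,y_4$ of $N^{8}$, not all zero, with $\sum y_i^2=0$.
\end{prop}
\textbf{Proof.}
We first check that
\begin{equation} \label{ereverse}
\vol(jv_1,\ldots,jv_4)=-\overline{\vol(v_1,\ldots,v_4)}.
\end{equation}
Identify $A_y$ and $A_{\s y}$ with $M_2(\C)$, and $\dagger$ with the conjugate transpose. Then identify $\Lambda_y$ and $\Lambda_{\s y}$ with $(M_2(\C),\det)$. The only automorphisms of this normed bimodule are $\pm1$, so $jv=\pm v^{\dagger}$. Transposition has determinant $-1$ on $M_2(\C)$, which gives (\ref{ereverse}).

The map $j$ and the real structure of $N$ induce an antilinear operator on $W=H^0(\Lambda\otimes N)$. We call it $j$ too, and use a bar for conjugation on sections of powers of $N$. The pairs $(v,jv)$ are the fixed points of the antilinear involution $(v,u)\mapsto(-ju,jv)$, so they are Zariski dense in $W\oplus W$. By generic generation, there are therefore $v_1,v_2\in W$ with
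$$r:=\vol(v_1,jv_1,v_2,jv_2)\neq0.$$
Equation (\ref{ereverse}) and $j^2=-1$ give $\bar r=-r$. Thus $r=i\rho$ for a non-zero real section $\rho$ of $N^4$.

The Gram matrix of $v_1,jv_1,v_2,jv_2$ consists of four blocks
$$\begin{pmatrix} \langle v_k,v_l\rangle & \langle v_k,jv_l\rangle\\ \langle jv_k,v_l\rangle & \langle jv_k,jv_l\rangle\end{pmatrix}=\begin{pmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{pmatrix}.$$
A matrix $x$ of this shape is a Hamilton quaternion whose four coefficients are real sections. Its determinant is $|x|^2$ and its adjugate is the conjugate quaternion $x^*$. So (\ref{evol}) reads
$$\det\begin{pmatrix}a&b\\c&d\end{pmatrix}=-\rho^2$$
for quaternions $a,b,c,d$ with coefficients in $N^2$. If $|a|^2\neq0$, the left side is $|a|^2\,|d-ca^{-1}b|^2$. Clearing denominators, we find
$$\bigl(|a|^2\rho\bigr)^2+\bigl|a(|a|^2d-ca^*b)\bigr|^2=0,$$
which is the required relation. If $|a|^2=0$ but $a\neq0$, we use the relation $|a|^2=0$. If $a=0$, we use $\rho^2+|bc|^2=0$. In these two cases we multiply by a power of a non-zero real section of $N$ to reach $N^8$.
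\qed

\section{An algebra on the quadric without real points} \label{smodel}

Let $Z\subset\PP^3$ be the real quadric $w^2+z_1^2+z_2^2+z_3^2=0$. Its complex points are the complex quaternions of norm zero up to scalar, that is, the lines spanned by $2\times2$ matrices of rank one. This identifies $Z(\C)$ with $\PP^1\times\PP^1$ in such a way that $\s$ acts on each factor by $(s:t)\mapsto(-\bar t:\bar s)$. Consequently, $\s$ has a lift to $\calo(a,b)$ with square $(-1)^{a+b}$. We abbreviate $\calo(a,a)$ to $\calo(a)$.

Let $(s:t)$ and $(x:y)$ be coordinates on the two factors. The three forms
$$u=(s^3x^2,\ t^3y^2,\ s^3y^2+t^3x^2)$$
have no common zero, so they define a rank two bundle $G$ by
\begin{equation} \label{eG}
0\lm\calo(-3,-2)\xrightarrow{\ u\ }\calo^{3}\lm G\lm0 .
\end{equation}

\begin{prop} \label{pmodel}
The algebra $A_Z=\send G$ has a quaternionic bimodule. Moreover $\ch_2(A_Z)=-36$ and $H^2(A_Z^0(-3))=0$, and there is an exact sequence
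\begin{equation} \label{eres}
0\lm\calo(0,2)^{3}\lm\calo(3,4)^{6}\lm A_Z^0(6)\lm0 .
\end{equation}
\end{prop}
\textbf{Proof.}
We have $\det G=\calo(3,2)$, so lemma~\ref{lexample} applies. Also $c_1(G)^2=c_2(G)=12$, whence $\ch_2(A_Z)=c_1^2-4c_2=-36$. Since $A_Z^0\simeq S^2G\otimes\calo(-3,-2)$, the symmetric square of (\ref{eG}) gives (\ref{eres}).

By Serre duality, it remains to show that every map $G\lm G(1)$ is multiplication by a section of $\calo(1)$. As $H^1(\calo(-2,-1))=0$, such a map lifts to a $3\times3$ matrix $m$ of forms of bidegree $(1,1)$. We have $mu=\lambda u$ for some form $\lambda$ of bidegree $(1,1)$, so the rows of $m-\lambda$ are syzygies of $u$. Now the entries of $u$ are linearly independent over $\C$ and lie in $\C[s^3,t^3,x^2,y^2]$. The monomials $sx,sy,tx,ty$ are linearly independent over this ring. Hence $m=\lambda$.
\qed \vspace{2mm}

From now on we fix a real surface $X$ and a very ample real line bundle $L$ with
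$$H^1(X,L^2)=H^2(X,L)=0 .$$
For example, we may take $\calo(m)$ on $\PP^2$ for any $m\geq1$, or any sufficiently high power of an ample bundle on an arbitrary $X$. Let $\delta=L.L$, and let $R_k$ be the space of real sections of $L^k$. On $X$ and its covers, $(k)$ denotes the twist by $L^k$. For a complex section $f$ of $L^2$ whose zero scheme is a smooth curve, let $Y_f$ be the double cover $w^2+f=0$ in the total space of $L$.

Choose $h_1,h_2,h_3\in R_1$ with no common complex zero. They define a finite flat map $\psi:X\lm\PP^2$ of degree $\delta$. By Kleiman's transversality theorem, after a general real change of coordinates on $\PP^2$ the section
$$f_0=h_1^2+h_2^2+h_3^2$$
defines a smooth curve. Then $Y_0:=Y_{f_0}$ is the fibre product $X\times_{\PP^2}Z$. We let $\phi:Y_0\lm Z$ be the projection, a real map of degree $\delta$ with $\phi^*\calo(1)=\calo(1)$.

Our hypothesis says that $\psi_*\calo_X$ is 3-regular in the sense of Castelnuovo and Mumford. It therefore has a presentation
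\begin{equation} \label{epres}
\calo(-4)^{b}\lm\calo(-3)^{a}\lm\psi_*\calo_X\lm0,
\end{equation}
and $L^k$ has no higher cohomology for $k\geq2$ (see \cite[section~1.8]{Laz}).

\begin{lemma} \label{lnumbers}
For $k\geq1$ we have $\delta\binom{k-1}{2}\leq h^0(L^k)\leq\delta\binom{k+2}{2}$. Furthermore, $K_X.L\leq3\delta$.
\end{lemma}
\textbf{Proof.}
By (\ref{epres}), the rank $\delta$ bundle $\psi_*\calo_X$ contains $\calo(-3)^{\delta}$, which gives the lower bound. Restricting to a smooth curve in $|L|$ gives $h^0(L^k)-h^0(L^{k-1})\leq k\delta+1$, and the upper bound follows. For the last claim, compare the coefficients of $k$ in the lower bound and in the Riemann-Roch formula.
\qed

\begin{prop} \label{pstart}
The algebra $A_0=\phi^*A_Z$ on $Y_0$ has a quaternionic bimodule. The bundle $A_0^0(6)$ is globally generated and
$$\ch_2(A_0)=-36\delta,\qquad H^2(A_0^0)=0,\qquad H^1(A_0^0(6))=0.$$
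\end{prop}
\textbf{Proof.}
Only the two vanishing statements are not immediate from proposition~\ref{pmodel}. The sheaf $E=\phi_*\calo_{Y_0}$ is the pullback of $\psi_*\calo_X$ to $Z$. By (\ref{epres}), it is a quotient of $\calo_Z(-3)^a$ whose kernel is a quotient of $\calo_Z(-4)^b$. Hence $H^2(A_0^0)=H^2(A_Z^0\otimes E)$ is a quotient of $H^2(A_Z^0(-3))^a=0$.

In the same way, $H^2(\calo_Z(-3,-1))=0$ gives $H^2(E(0,2))=0$. The vanishing of $H^1(\calo_Z(0,1))$ and $H^2(\calo_Z(-1,0))$ gives $H^1(E(3,4))=0$. Tensoring (\ref{eres}) with $E$ now shows $H^1(A_0^0(6))=0$.
\qed

\section{Deforming the double cover} \label{sdeform}

Sections of $L^2$ have a well defined sign at real points. Let $P\subset R_2$ be the open convex cone of sections which are positive on $X(\R)$. It contains $f_0$, and is all of $R_2$ if $X(\R)$ is empty. Let $T\subset R_2\otimes\C$ be the Zariski open set of sections which define smooth curves. For $f\in P\cap T$, the surface $Y_f$ is real and has no real points.

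\begin{lemma} \label{lconnected}
The set $P\cap T$ is connected.
\end{lemma}
\textbf{Proof.}
Embed $X$ by $L^2$. If the dual variety is a hypersurface, then a general tangent hyperplane is tangent at just one point, by biduality \cite[chapter~1]{GKZ}. So in any case, the complex sections with two or more singular points lie in a closed subset of codimension at least two. If $f\in P$ is singular at a point, then this point is not real and $f$ is also singular at its conjugate. Thus $P\setminus T$ lies in a real algebraic set of codimension at least two, which cannot disconnect $P$.
\qed

\begin{thm} \label{talgebra}
For every $f$ in a dense subset of $P\cap T$, there is a holomorphic quaternion algebra $A$ on $Y_f$ which has a quaternionic bimodule, and such that $\ch_2(A)=-36\delta$ and $A(6)$ is globally generated.
\end{thm}
\textbf{Proof.}
Apply proposition~\ref{pdeform} to $A_0$ and the family of surfaces $Y_t$, $t\in T$. We obtain a connected \'etale neighbourhood $\pi:S\lm T$ of $f_0$ and a family of algebras $A_s$ on $Y_{\pi(s)}$. They all have $\ch_2=-36\delta$. Since $H^1(A_0^0(6))=0$, the sections of $A_0^0(6)$ extend to nearby fibres. After shrinking $S$, we may therefore assume that every $A_s(6)=\calo(6)\oplus A_s^0(6)$ is globally generated.

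The pairs $(t,b)$ with $b\in H^2(Y_t(\C),\Z/2)$ form a finite covering space of $T$. Let $T'$ be the connected component containing $(f_0,w_2(A_0))$. By the Riemann existence theorem, it is an irreducible variety, finite and \'etale over $T$. The continuous map
$$S\lm T',\qquad s\mapsto(\pi(s),w_2(A_s))$$
is given by a section of the finite \'etale cover $T'\times_TS\lm S$. It is thus algebraic and \'etale, and its image is a non-empty Zariski open set. The complement of the image maps onto a proper closed subset $\Delta\subset T$.

Now let $f\in(P\cap T)\setminus\Delta$. Such $f$ are dense in $P\cap T$. By lemma~\ref{lconnected}, we can join $f_0$ to $f$ by a smooth path in $P\cap T$. Conjugation acts freely on the family of surfaces over this path. Ehresmann's theorem, applied to the quotient family, trivialises it $\s$-equivariantly. Let $\gamma:Y_f(\C)\lm Y_0(\C)$ be the resulting diffeomorphism.

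The topological algebra $\gamma^*A_0$ has a quaternionic bimodule, and by construction $(f,w_2(\gamma^*A_0))$ lies in $T'$. As $f\notin\Delta$, there is some $s\in S$ over $f$ with $w_2(A_s)=w_2(\gamma^*A_0)$. Proposition~\ref{ptransport} shows that $A_s$ has a quaternionic bimodule.
\qed \vspace{2mm}

The bimodule just found is holomorphic, and we can locate its sections with Riemann-Roch.

\begin{prop} \label{pgenerated}
Let $A$ be as in theorem~\ref{talgebra} and $\Lambda$ be a quaternionic bimodule for it. Then $\Lambda(29)$ is generically generated.
\end{prop}
\textbf{Proof.}
Write $Y=Y_f$. Since $L$ is real, $A^{\dagger}(6)$ is globally generated as well. Hence so is $(\send\Lambda)(12)=A(6)\otimes A^{\dagger op}(6)$. It follows that if $F$ is a line bundle with $H^0(\Lambda\otimes F)\neq0$, then $\Lambda\otimes F(12)$ is generically generated. So it suffices to show $H^0(\Lambda(17))\neq0$.

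Suppose that $H^2(\Lambda(17))\neq0$. The bundle $\Lambda$ is self-dual, so Serre duality gives a non-zero section of $\Lambda\otimes\omega_Y(-17)$. Then $\Lambda\otimes\omega_Y(-5)$ is generically generated. As $\det\Lambda$ is trivial, the fourth power of $\omega_Y(-5)$ has a non-zero section. But $\omega_Y(-5)$ is the pullback of $K_X-4L$, which has negative degree by lemma~\ref{lnumbers}. This contradiction shows that $H^2(\Lambda(17))=0$.

Conjugation preserves the orientation of $Y(\C)$, so $\ch_2(A^{\dagger})=\ch_2(A)$. Thus
$$8\ch_2(\Lambda)=\ch_2(\send\Lambda)=4\ch_2(A)+4\ch_2(A^{\dagger})$$
gives $\ch_2(\Lambda)=-36\delta$. Using lemma~\ref{lnumbers} again,
$$\chi(\Lambda(17))=4\bigl(\chi(X,L^{17})+\chi(X,L^{16})\bigr)-36\delta\geq4(120+105)\delta-36\delta>0 .$$
Hence $H^0(\Lambda(17))\neq0$.
\qed

\section{Degree Bounds for Sums of Squares} \label{ssquares}

We keep the notation of the last two sections. Combining what we have so far gives five squares.

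\begin{thm} \label{tfive}
Let $f\in R_2$ be non-negative on $X(\R)$. Then there are $\alpha\in R_{232}^5$ and $\beta\in R_{231}^5$, not both zero, such that
$$|\alpha|^2=f|\beta|^2,\qquad\sum\alpha_i\beta_i=0 .$$
\end{thm}
\textbf{Proof.}
Suppose first that $f$ is as in theorem~\ref{talgebra}. Propositions~\ref{pgenerated} and~\ref{pgram} give real sections $y_0,\ldots,y_4$ of $\calo_{Y_f}(232)$, not all zero, with $\sum y_i^2=0$. Write $y_i=\alpha_i+w\beta_i$ and recall $w^2=-f$. The two equations are the even and odd parts of this relation.

The equations are homogeneous in $(\alpha,\beta)$, so we may normalise solutions to lie on a sphere. By compactness, the set of $f\in R_2$ which admit a non-zero solution is closed. It contains a dense subset of $P$, hence the closure of $P$. Any non-negative $f$ is the limit of $f+\varepsilon f_0\in P$ as $\varepsilon\to0^+$.
\qed

\begin{cor}
If $X(\R)$ is empty, then there are five real sections of $L^{232}$, not all zero, whose squares sum to zero.
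\end{cor}
\textbf{Proof.}
Take $f=-h_1^2$. Then $|\alpha\pm h_1\beta|^2=0$ for both signs, and at least one of the two tuples is non-zero.
\qed \vspace{2mm}

To pass from five squares to four, we run one step of Pfister's argument \cite{P} and record the degrees. Note that $R=\bigoplus R_k$ and $R\otimes\C$ are domains.

\begin{lemma} \label{lpfister}
Let $e\geq30$ be even, and let $g=x_0^2+\ldots+x_4^2$ with $x_i\in R_e$. Then there are $\mu\in R_{27e}^4$ and $\nu\in R_{26e}^4$, not both zero, with $|\mu|^2=g|\nu|^2$.
\end{lemma}
\textbf{Proof.}
A solution of lower degree will do, since we can multiply it by a power of $h_1$. Put $\zeta=x_0+ix_1$ and $b=x_2^2+x_3^2$. If $\zeta=0$ or $x_2+ix_3=0$, then $g$ is a sum of three squares and we are done. We assume otherwise.

Let $B=R\oplus RI\oplus RJ\oplus RIJ$ be the graded algebra with $I,J$ in degree $e$ and relations $I^2=g$, $J^2=-b$, $IJ=-JI$. Write $*$ for its standard involution. The norm
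$$n(\xi)=\xi\xi^*=\xi_0^2-g\xi_1^2+b\xi_2^2-gb\,\xi_3^2$$
is multiplicative. For $\lambda,\lambda'\in B$ we have
$$n(\lambda)+n(\lambda')=\bigl[\lambda_0^2+\lambda_0'^2+b(\lambda_2^2+\lambda_2'^2)\bigr]-g\bigl[\lambda_1^2+\lambda_1'^2+b(\lambda_3^2+\lambda_3'^2)\bigr].$$
Here $b(\lambda_k^2+\lambda_k'^2)$ is the sum of the squares of the real and imaginary parts of $(x_2+ix_3)(\lambda_k+i\lambda_k')$. So it suffices to find $\lambda,\lambda'$, not both zero and of a common degree at most $27e$, with $n(\lambda)+n(\lambda')=0$. We will use the element $\theta=x_4+I+J$, for which $n(\theta)=-\zeta\bar\zeta\neq0$.

Consider the equation
\begin{equation} \label{etsen}
n(z)=\zeta\tau^2,\qquad z\in B_{9e}\otimes\C,\quad\tau\in R_{17e/2}\otimes\C .
\end{equation}
It is a system of homogeneous quadratic equations over $\C$, whose unknowns are sections of degrees $9e,8e,8e,7e$ and $17e/2$. By lemma~\ref{lnumbers}, there are at least $\frac{\delta}{2}(\frac{1321}{4}e^2-\frac{243}{2}e)$ scalar unknowns and at most $\frac{\delta}{2}(324e^2+54e+2)$ equations. The first number is larger when $e\geq30$, so (\ref{etsen}) has a non-zero solution. Since $\zeta\neq0$, it has $z\neq0$. Write $z=\xi+i\eta$ with $\xi,\eta\in B_{9e}$. Multiplying $(z,\tau)$ by $i$ if need be, we may assume $\xi\neq0$.

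If $n(\xi)=0$, we take $(\lambda,\lambda')=(\xi,0)$. So assume $n(\xi)\neq0$, which ensures $\theta\xi\neq0$. If $\tau=0$, then $\xi$ and $\eta$ are orthogonal and have the same norm. Hence $n(x_0\xi+x_1\eta)=\zeta\bar\zeta\,n(\xi)$ and we take $(\lambda,\lambda')=(x_0\xi+x_1\eta,\theta\xi)$. Finally, if $\tau\neq0$, we take
$$\lambda=(\xi+i\eta)\,\xi^*\,(\xi-i\eta)=n(\xi)\xi+\eta\xi^*\eta,\qquad\lambda'=\tau\bar\tau\,\theta\xi .$$
Both lie in $B_{27e}$, and (\ref{etsen}) gives $n(\lambda)=\zeta\bar\zeta(\tau\bar\tau)^2n(\xi)=-n(\lambda')$.
\qed

\begin{thm} \label{tfour}
Let $X$ be a real surface with real points, and let $L$ be a very ample real line bundle with $H^1(X,L^2)=H^2(X,L)=0$. Put $c=12527$. For every real section $f$ of $L^2$ which is non-negative on $X(\R)$, there are real sections $\mu_1,\ldots,\mu_4$ of $L^{c+1}$ and $\nu_1,\ldots,\nu_4$ of $L^{c}$, with the $\nu_i$ not all zero, such that
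$$(\nu_1^2+\nu_2^2+\nu_3^2+\nu_4^2)\,f=\mu_1^2+\mu_2^2+\mu_3^2+\mu_4^2 .$$
In particular, if $f$ is a non-negative ternary form of degree $d$, then $q^2f$ is a sum of four squares of forms for some non-zero form $q$ of degree $cd$.
\end{thm}
\textbf{Proof.}
We may assume $f\neq0$. The real points are Zariski dense in $X$, so a sum of non-negative sections vanishes only if every term does.

Take $\alpha,\beta$ as in theorem~\ref{tfive}, numbered so that $(\alpha_0,\beta_0)\neq0$. Then $r=\alpha_0^2+f\beta_0^2$ is a non-zero element of $R_{464}$. In $R[w]/(w^2+f)$ we have $\sum_{i=0}^4(\alpha_i+w\beta_i)^2=0$. Multiply this by $(\alpha_0-w\beta_0)^2$ and take the even part. The result is a relation
$$g:=r^2+|\alpha'|^2=f|\beta'|^2,\qquad\alpha'\in R_{464}^4,\quad\beta'\in R_{463}^4 .$$
Here $g\neq0$, so $\beta'\neq0$.

Lemma~\ref{lpfister} with $e=464$ gives $|\mu|^2=g|\nu'|^2$, where $\mu$ has degree $27e=c+1$. We have $\nu'\neq0$, for otherwise $\mu$ would vanish too. Let $\nu=\beta'\nu'$ be the product of Hamilton quaternions. It has degree $463+26e=c$, and $|\nu|^2=|\beta'|^2|\nu'|^2\neq0$. Thus $|\mu|^2=f|\nu|^2$, as required.

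For ternary forms of degree $d>0$, take $X=\PP^2$, $L=\calo(d/2)$ and $q=|\nu|^2$. Then $q^2f=|\mu\nu|^2$.
\qed

\end{document}
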